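# Compactness of the $\bar\partial$-Neumann operator does not imply Property (P) in $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a bounded pseudoconvex domain in $\mathbb C^2$ with $C^\infty$ boundary whose $\bar\partial$-Neumann operator is compact, although the boundary satisfies neither Catlin's Property $(P)$ nor McNeal's Property $(\tilde P)$. Thus the equivalence proved by Christ and Fu for Hartogs domains fails for general domains. We deduce counterexamples in every dimension $n\ge2$ and every form degree $1\le q\le n-1$, with no $q$-dimensional complex manifold in the boundary. The mechanism is a non-abelian Aharonov–Bohm effect.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain with smooth ($C^\infty$) boundary. The $\bar\partial$-Neumann operator $N_q$ is the inverse of $\Box=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$ on $(0,q)$-forms. It is compact exactly when $\Box$ has discrete spectrum. A central question is whether this is characterized by the potential theory of the boundary.

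Write $H_\lambda(\xi)=\sum\lambda_{z_j\bar z_k}\xi_j\bar\xi_k$. The boundary satisfies $(P_q)$ if for every $M$ there is a $C^2$ function $\lambda$ near $b\Omega$ with $0\le\lambda\le1$ and
$$\sum_{i=1}^qH_\lambda(e_i)\ge M\quad\text{on } b\Omega,\text{ for all orthonormal }e_1,\dots,e_q\in\mathbb C^n. \tag{1}$$
It satisfies $(\tilde P_q)$ if the same holds with $0\le\lambda\le1$ replaced by
$$\sum_{i=1}^q|\partial\lambda(e_i)|^2\le\sum_{i=1}^qH_\lambda(e_i). \tag{2}$$
The usual formulations of $(\tilde P_q)$ [Mc, St2] imply this one. So does $(P_q)$, on replacing $\lambda$ by $e^{\lambda-1}$. We omit the index when $q=1$.

### Previous results

- Catlin [Ca] and McNeal [Mc] proved that their respective properties imply compactness.
- Compactness of $N_q$ is equivalent to $(P_q)$ on convex domains (Fu–Straube [FS1]).
- Christ and Fu [CF], following Matheos [Ma] and Fu–Straube [FS2], took up the question of whether compactness is equivalent to $(P)$ for smooth bounded pseudoconvex domains in $\mathbb C^2$. They proved the equivalence for Hartogs domains. They also gave a *nonsmooth* counterexample for a suitably defined Kohn Laplacian.
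- Wang, Yuan and Zhang [WYZ] recently found a smooth domain in $\mathbb C^3$ on which $N_1$ is compact while $(P)$ and $(\tilde P)$ fail. The properties fail because the boundary contains an analytic disc.

The last mechanism is unavailable in $\mathbb C^2$, and more generally whenever the Levi form has at most one zero eigenvalue, because discs then obstruct compactness [SS]. To my knowledge the question in $\mathbb C^2$ has remained open.

### New results

**Theorem 1.** *There is a smooth bounded pseudoconvex domain $\Omega\subset\mathbb C^2$ such that $N_1$ is compact, but $b\Omega$ satisfies neither $(P)$ nor $(\tilde P)$.*

This is the case $n=2$ of the following theorem.

**Theorem 2.** *For every $n\ge2$ and $1\le q\le n-1$ there is a smooth bounded pseudoconvex domain in $\mathbb C^n$ such that:*

(a) *$N_q$ is compact;*

(b) *the boundary satisfies neither $(P_q)$ nor $(\tilde P_q)$;*

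(c) *the boundary contains no $q$-dimensional complex manifold, and if $q=1$ the Levi form has at most one zero eigenvalue at each point.*

### The idea

On a Hartogs domain the problem splits into scalar magnetic Schrödinger operators, one for each frequency. Christ and Fu use the pigeonhole principle to find frequencies at which all relevant magnetic fluxes are nearly invisible. Motivated by the $\bar\partial$-problem, Dall'Ara [Da] showed that a *vector-valued* Schrödinger operator can have discrete spectrum when its scalar comparison operator does not. We produce this phenomenon on a boundary in $\mathbb C^2$ by replacing the rotation group with $SU(1,1)$.

The essential part of our boundary is a circle bundle whose curvature, over a square, is carried by tiny holes. A loop around a hole moves the fibre by about $2^{-p}$, where $p$ depends on the hole. The commutator of two suitable loops moves it by about $2^{-p-p'}$. Hence about $\sqrt m$ holes suffice to control $m$ dyadic frequency ranges. This saving lets the holes have small total capacity, which destroys $(P)$, while the curvature stays smooth.

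Several ingredients have precedents. Holes of small capacity and the Aharonov–Bohm effect appear in [Si, Ma, CF]. Non-Hartogs domains with disc fibres appear in [Be]. Flows along complex tangential curves were used to prove compactness in [St1]. Our exponents form a thin additive basis, as in the classical constructions of Raikov and Stöhr. The use of Möbius maps near the identity was suggested by [BY], although no result from that paper is needed.

### Standard results used

**(S1)** If real vector fields $X,Y,[X,Y]$ span the tangent space, then $\|u\|+\|Xu\|+\|Yu\|$ locally controls a Sobolev norm of positive order [Hö].

**(S2)** A smooth bounded pseudoconvex domain has a smooth defining function $r_*$ such that $-(-r_*)^{\alpha_*}$ is plurisubharmonic in the domain for some $\alpha_*\in(0,1)$ [DF].

**(S3)** $N_q$ is compact if the forms $u\in C^\infty_{(0,q)}(\overline\Omega)\cap\operatorname{Dom}\bar\partial^*$ with $\|u\|^2+\|\bar\partial u\|^2+\|\bar\partial^*u\|^2\le1$ are precompact in $L^2$. For such forms the Morrey–Kohn identity gives
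$$\sum_{J,j}\|\partial u_J/\partial\bar z_j\|^2+\int_{b\Omega}\Lambda_q|u|^2\le\|\bar\partial u\|^2+\|\bar\partial^*u\|^2,$$
where $\Lambda_q$ is the sum of the $q$ smallest eigenvalues of the normalized Levi form [St2, Chapters 2 and 4].

Unlabelled norms are $L^2$ norms. We fix a sufficiently small absolute constant $\eta>0$, and then a sufficiently large integer $k_0$. The constants in $O(\eta)$ are absolute.

## 2. The connection

### 2.1. Three matrices

Matrices act on the Riemann sphere by Möbius maps, written $G\cdot\zeta$. The group $SU(1,1)$ preserves the unit circle, which we identify with $\mathbb T=\mathbb R/2\pi\mathbb Z$. Its Lie algebra consists of the matrices
$$B=\frac i2\begin{pmatrix}c&\bar b\\-b&-c\end{pmatrix},\qquad c\in\mathbb R,\ b\in\mathbb C .$$
The matrix $B$ generates the vector field $\widehat B(t)\partial_t$ on $\mathbb T$, where $\widehat B(t)=c+\operatorname{Re}(be^{it})$. Define $E_0,E_1,E_2$ by
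$$\widehat E_0=1,\qquad\widehat E_1=2+\cos t,\qquad\widehat E_2=2+\sin t .$$
These three functions are positive. The map $B\mapsto[E_0,B]$ sends $(c,b)$ to $(0,-ib)$, so
$$\widehat{[E_0,E_1]}=\sin t,\qquad\widehat{[E_0,E_2]}=-\cos t. \tag{3}$$

### 2.2. The holes

Let $S=[0,1]^2\subset\mathbb C$. For $k\ge k_0$ put
$$m_k=81^k,\qquad \ell_k=16^{-k},\qquad a_k=\frac{\ell_k}{18\cdot3^k},\qquad\rho_k=2^{-64^k}.$$
We take $k_0$ so large that $\rho_k<a_k/8$, $24\ell_k\le1$ and $2^{-m_k}\le\eta$ for all $k\ge k_0$.

The *labels of generation $k$* are the following $321\cdot9^k$ pairs $(\nu,p)$:
$$(0,\ m_k+i),\quad 0\le i<9^k;\qquad\quad(\nu,\ m_k+9^ki),\quad\nu\in\{1,2\},\ \ 0\le i<160\cdot9^k .$$
All satisfy $m_k\le p<161m_k$. Division with remainder gives:

**(A)** Every integer $N\in[2m_k,2m_{k+1})$ can be written $N=p+p'$, where $(0,p)$, $(1,p')$ and $(2,p')$ are labels of generation $k$.

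We now construct open discs, called *holes*, by induction on $k\ge k_0$. There will be at most $321\cdot36^k$ holes of generation $k$, each of radius $\rho_k$.

Call a closed dyadic square $Q\subset S$ of side $2^{-k}$ *active* if the holes of earlier generations cover at most half of its area. In each active $Q$ choose a closed axis-parallel square $C_Q$ of side $\ell_k$, called a *cluster*, which misses all earlier holes and all clusters of generation $k-1$.

To see that this is possible, take as centre any point of $Q$ at distance greater than $\ell_k$ from those sets and from $bQ$. The excluded area is at most
$$\tfrac12|Q|+C\Big(2^{-k}\ell_k+\ell_k\sum_{k_0\le i<k}36^i\rho_i+36^k\ell_k^2+4^k\ell_{k-1}^2\Big)=\big(\tfrac12+o(1)\big)4^{-k}.$$
This is less than $|Q|$ when $k_0$ is large.

Divide $C_Q$ into $324\cdot9^k$ *cells* of side $a_k$, and assign the labels of generation $k$ to distinct cells. At the centre of each labelled cell place a hole of radius $\rho_k$ with that label. This completes the induction. The holes are pairwise disjoint, and:

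**(B)** A hole meeting a cluster of generation $k$ is either one of that cluster's own holes or has generation at least $k+2$.

Let $K$ be the compact set obtained by removing all holes from $S$. Let $U_k$ be the union of the active squares of side $2^{-k}$.

**Lemma 3.** *The set $K$ has empty interior, and almost every point of $K$ lies in $U_k$ for all large $k$. There is a nonzero bounded real function $v\in W^{1,2}(\mathbb C)$ that vanishes outside $K$.*

*Proof.* A small dyadic square inside $K$ would be active and so would contain a hole. Hence $K$ has empty interior. The second assertion follows from the Lebesgue density theorem.

For a hole $D$ with centre $c$ and radius $\rho_k$, put
$$\psi_D(z)=\min\Big\{1,\ \frac{\log^+(\sqrt{\rho_k}/|z-c|)}{\log(1/\sqrt{\rho_k})}\Big\}.$$
Then $\psi_D=1$ on $D$ and $\|\psi_D\|^2_{W^{1,2}}\le C64^{-k}$. Therefore $\psi=\sup_D\psi_D$ belongs to $W^{1,2}$, with
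$$\|\psi\|_{W^{1,2}}^2\le\sum_D\|\psi_D\|^2_{W^{1,2}}\le C\sum_k(36/64)^k<\infty .$$
It vanishes outside a set of area at most $321\pi\sum_{k\ge k_0}36^k\rho_k<1$. Take $v=\theta(1-\psi)$ with a suitable real $\theta\in C_c^\infty(\operatorname{int}S)$. ∎

### 2.3. The curvature

Fix a smooth $\beta\ge0$ with $\int\beta=1$ that is positive exactly on the open unit disc. For a hole $D$ with centre $c$, generation $k$ and label $(\nu,p)$, set
$$F_D(z)=2^{-p}\rho_k^{-2}\,\beta\big((z-c)/\rho_k\big)\,E_\nu .$$
The sum of the $F_D$ of generation $k$ has $C^j$ norm at most
$$C_j\,2^{-81^k+(j+2)64^k}. \tag{4}$$
This is summable in $k$ for every $j$.

Let $\beta_*\ge0$ be a smooth function with small supremum whose zero set is exactly $S$. With $z=x+iy$, define
$$F=\beta_*E_0+\sum_DF_D,\qquad A(x,y)=-\int_0^xF(x',y)\,dx'.$$
Both are smooth. The function $\widehat F(z,t)$ is nonnegative and vanishes exactly on $K\times\mathbb T$. Taking $k_0$ large and $\beta_*$ small, we have $|A|\le\eta$ on $\{|z|\le5\}$.

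By (4), the curvature in holes of generation at least $k+2$ is bounded by $2^{-162m_k}$. Together with (B), this gives, for a hole $D$ with label $(\nu,p)$,
$$|F-F_D|\le\eta\,2^{-p}\quad\text{on the cell of }D. \tag{5}$$

On $\mathbb C\times\mathbb T$ define
$$X=\partial_x,\qquad Y=\partial_y+\widehat A(z,t)\,\partial_t,\qquad\text{so that}\quad[X,Y]=-\widehat F\,\partial_t .$$

## 3. The holonomy estimate

Let $\gamma(\theta)=x(\theta)+iy(\theta)$ be a unit-speed polygonal path in $S$ of length at most $1$. Its parallel transport $T(\theta)\in SU(1,1)$ solves
$$T'=y'A(\gamma)T,\qquad T(0)=I.$$
Thus $T=I+O(\eta)$, and the circle maps $T(\theta)$ have derivative between $1/2$ and $2$. The curve $(\gamma(\theta),T(\theta)\cdot t)$ has velocity $x'X+y'Y$. For a loop, the final value of $T$ is its *holonomy*.

**Lemma 4.** *Let $Q$ be active of side $2^{-k}$, let $z_Q$ be the centre of $C_Q$, and let $N\in[2m_k,2m_{k+1})$ be an integer. There are loops $\Gamma_1,\Gamma_2$ based at $z_Q$, each made of $24$ segments of length at most $\ell_k$, with the following property. For $|\xi|<a_k/8$, the translate $\Gamma_\nu+\xi$ lies in $Q$ and has holonomy*
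$$T_\nu=I+2^{-N}\big([E_0,E_\nu]+O(\eta)\big). \tag{6}$$

*Proof.* Let $D$ be one of the cluster's own holes, with label $(\nu,p)$. Consider the axis-parallel square of side $a_k/2$ concentric with $D$. Let $\gamma_D$ go straight from $z_Q$ to its lower left corner, once around it counterclockwise, and straight back. This loop has six segments.

After translation by $\xi$, the square becomes a square $R=[x_1,x_2]\times[y_1,y_2]$ that still contains $D$ and still lies in the cell of $D$. In particular $\gamma_D+\xi\subset C_Q$.

Let $V_i(y)$ be the transport along $x=x_i$ from height $y_1$ to height $y$. Horizontal transport is trivial, so the holonomy around $R$ is $V_1(y_2)^{-1}V_2(y_2)$. We have
$$(V_1^{-1}V_2)'=V_1^{-1}\big(A(x_2,y)-A(x_1,y)\big)V_2 .$$
By (5), the holonomy around $R$ is therefore
$$I-\iint_RV_1(y)^{-1}F(x,y)V_2(y)\,dx\,dy=I-2^{-p}\big(E_\nu+O(\eta)\big).$$
The holonomy of $\gamma_D+\xi$ is conjugate to this by a matrix $I+O(\eta)$, so it has the same form.

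Write $N=p+p'$ as in (A). Let $J,J'$ be the holonomies just computed for the holes labelled $(0,p)$ and $(\nu,p')$. Take for $\Gamma_\nu$ the commutator of the two loops, ordered so that its translate has holonomy $JJ'J^{-1}J'^{-1}$. Then (6) follows from the identity
$$JJ'J^{-1}J'^{-1}-I=[J-I,\,J'-I]\,J^{-1}J'^{-1}.\qquad∎$$

Say that a function *has frequency $2^j$* if its Fourier series in $t$ contains only modes $e^{ilt}$ with $2^{j-1}\le|l|\le2^{j+1}$.

**Lemma 5.** *Let $T_1,T_2$ be as in Lemma 4, with $N=j+8$. If $\varphi\in L^2(\mathbb T)$ has frequency $2^j$, then*
$$\|\varphi\|\le2^{11}\sum_{\nu=1}^2\|\varphi\circ T_\nu-\varphi\|.$$

*Proof.* Put $\sigma=2^{-N}\le\eta$. By (3) and (6), $T_\nu$ acts as $t\mapsto t+\sigma b_\nu(t)$, where
$$b_1=\sin t+O(\eta),\qquad b_2=-\cos t+O(\eta).$$
So $|b_\nu|\le2$ and $b_1^2+b_2^2\ge1/4$. It follows that
$$\sum_\nu\|\sigma b_\nu\varphi'\|\ge\tfrac12\sigma\|\varphi'\|\ge2^{-10}\|\varphi\|.$$
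On the other hand, the Taylor series of the trigonometric polynomial $\varphi$ gives
$$\|\varphi\circ T_\nu-\varphi-\sigma b_\nu\varphi'\|\le\sum_{i\ge2}\frac{(2\sigma\,2^{j+1})^i}{i!}\|\varphi\|\le2^{-12}\|\varphi\|,$$
because $2\sigma\,2^{j+1}=2^{-6}$. Since $2^{-10}-2\cdot2^{-12}=2^{-11}$, the lemma follows. ∎

Let $\Delta=\{|z|<2\}$. For $u\in C_c^\infty(\Delta\times\mathbb T)$ put
$$\|u\|_{\mathcal H}^2=\|u\|^2+\|Xu\|^2+\|Yu\|^2,$$
$$g(z)=\|u(z,\cdot)\|_{L^2(\mathbb T)},\qquad e(z)=\int_{\mathbb T}\big(|Xu|^2+|Yu|^2\big)\,dt .$$
The function $g$ is Lipschitz, and
$$\partial_xg^2=2\operatorname{Re}\int\bar u\,Xu\,dt,\qquad\partial_yg^2=2\operatorname{Re}\int\bar u\,Yu\,dt+\int(\partial_t\widehat A)|u|^2dt .$$
This yields the diamagnetic inequality
$$|\nabla g|^2\le C(e+g^2)\quad\text{a.e.} \tag{7}$$

**Proposition 6.** *If $u\in C_c^\infty(\Delta\times\mathbb T)$ has frequency $2^j$, and $2m_k\le j+8<2m_{k+1}$ with $k\ge k_0$, then*
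$$\int_{U_k}g^2\le C\,(3/4)^k\,\|u\|_{\mathcal H}^2 .$$

*Proof.* Fix an active square $Q$ of side $2^{-k}$, and take the loops of Lemma 4 for $N=j+8$. Let $z=z_Q+\xi$ with $|\xi|<a_k/8$. Integrate the derivative of $u$ along the lifts of $\Gamma_\nu+\xi$. Minkowski's inequality, the derivative bound for the circle maps, and Cauchy–Schwarz give
$$\|u(z,\cdot)\circ T_\nu-u(z,\cdot)\|^2\le2\Big(\int_{\Gamma_\nu+\xi}e^{1/2}\Big)^2\le48\,\ell_k\int_{\Gamma_\nu+\xi}e .$$
By Lemma 5,
$$g(z_Q+\xi)^2\le C\ell_k\sum_\nu\int_{\Gamma_\nu+\xi}e .$$

Now average over $\xi$. A disc of radius $a_k/8$ meets a segment in length at most $a_k/4$. By Fubini's theorem, each segment therefore contributes at most $\frac{a_k}{4}\int_Qe$ to the $\xi$-integral of $\int_{\Gamma_\nu+\xi}e$. With $D_*=\{|z-z_Q|<a_k/8\}$ we obtain
$$\frac1{|D_*|}\int_{D_*}g^2\le C\frac{\ell_k}{a_k}\int_Qe\le C\,3^k\int_Qe .$$

Join $D_*$ to $Q$ by a chain of $O(k)$ nested squares whose successive sizes are comparable. By the planar Poincaré inequality, successive means of $g$ differ by at most $C\|\nabla g\|_{L^2(Q)}$. One more use of that inequality gives
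$$\int_Qg^2\le C\,4^{-k}\Big(3^k\int_Qe+k^2\int_Q|\nabla g|^2\Big).$$
Sum over $Q$ and apply (7). ∎

## 4. A compact embedding

**Proposition 7.** *The set $\{u\in C_c^\infty(\Delta\times\mathbb T):\|u\|_{\mathcal H}\le1\}$ is precompact in $L^2$.*

*Proof.* **Step 1: a single frequency.** Let $\varepsilon_j$ be the supremum of $\|u\|^2/\|u\|^2_{\mathcal H}$ over nonzero $u$ of frequency $2^j$. We claim that $\varepsilon_j\to0$.

Otherwise, along a sequence $j\to\infty$, there are functions $u_j$ of frequency $2^j$ with $\|u_j\|=1$ and $\|u_j\|_{\mathcal H}\le C$. They tend weakly to $0$. By (7) and Rellich's theorem, we may assume that the corresponding $g_j$ converge in $L^2(\Delta)$ to a function $g$ with $\|g\|=1$.

On $(\Delta\setminus K)\times\mathbb T$, the fields $X,Y,[X,Y]$ span. By (S1), $u_j\to0$ in $L^2_{\rm loc}$ there. Thus $g=0$ a.e. outside $K$.

By Proposition 6, $\int_{U_k}g^2\to0$ along a sequence $k\to\infty$. Lemma 3 and Fatou's lemma give $\int_Kg^2=0$. Hence $g=0$, a contradiction.

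**Step 2: summing frequencies.** Fix a real $\phi\in C_c^\infty((\frac12,2))$ with
$$\sum_{j\in\mathbb Z}\phi(2^jx)^2=1\qquad(x>0). \tag{8}$$
For $l\in\mathbb Z$ let $\phi_j(l)=\phi(2^{-j}|l|)$ if $j\ge0$, and let $\phi_{-1}$ be the indicator of $\{0\}$. Let $\Pi_j$ be the corresponding Fourier multipliers in $t$, so that $\sum_{j\ge-1}\Pi_j^2=I$.

Each $\Pi_j$ commutes with $X$, and $\widehat A$ is a trigonometric polynomial of degree at most one in $t$. Moreover,
$$[\Pi_j,e^{\pm it}\partial_t]e^{ilt}=il\big(\phi_j(l\pm1)-\phi_j(l)\big)e^{i(l\pm1)t},\qquad\sum_jl^2|\phi_j(l\pm1)-\phi_j(l)|^2\le C.$$
Hence $\sum_j\|[\Pi_j,Y]u\|^2\le C\|u\|^2$, and so $\sum_j\|\Pi_ju\|_{\mathcal H}^2\le C\|u\|_{\mathcal H}^2$. For $\|u\|_{\mathcal H}\le1$ this gives
$$\Big\|\sum_{j>J}\Pi_j^2u\Big\|^2\le\sum_{j>J}\|\Pi_ju\|^2\le C\sup_{j>J}\varepsilon_j ,$$
which tends to $0$ as $J\to\infty$. For fixed $J$, the functions $\sum_{j\le J}\Pi_j^2u$ are bounded in $W^{1,2}(\Delta\times\mathbb T)$. Rellich's theorem completes the proof. ∎

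## 5. The domain in $\mathbb C^2$

### 5.1. Embedding the circle bundle

There is a smooth matrix function $G$ on $\{|z|<4\}$ with
$$\partial_{\bar z}G=-\tfrac i2GA,\qquad G=I+O(\eta). \tag{9}$$
Indeed, let $0\le\chi_0\le1$ be a smooth cutoff supported in $\{|z|<5\}$ and equal to $1$ on $\{|z|\le4\}$. The equation
$$G=I-\tfrac i2\,\frac1{\pi z}*(\chi_0GA)$$
has a continuous solution on $\{|z|\le5\}$ by the contraction principle. Elliptic regularity makes it smooth.

On $\{|z|<4,\ |w|<4\}$ define
$$\zeta(z,w)=G(z)^{-1}\cdot w,\qquad r_0=|\zeta|^2-1 .$$
The function $\zeta$ is smooth and is holomorphic in $w$, with $\zeta=w+O(\eta)$ and $\zeta_w=1+O(\eta)$. The hypersurface $\mathcal M=\{r_0=0\}$ is parametrized by
$$(z,t)\mapsto\big(z,\ G(z)\cdot e^{it}\big).$$

In these coordinates put $L=\frac12(X-iY)$. Then $Lz=1$ and $\bar Lz=0$. Let $\mathsf D$ be the differential of the holomorphic map $G\mapsto G\cdot e^{it}$. Then $\partial_{\bar z}w=\mathsf D(\partial_{\bar z}G)$ and $\widehat A\,\partial_tw=\mathsf D(GA)$. By (9),
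$$\bar Lw=\mathsf D\big(\partial_{\bar z}G+\tfrac i2GA\big)=0 .$$
So $L$ spans $T^{1,0}\mathcal M$. Also $\partial r_0(\partial_t)=\bar\zeta\cdot i\zeta=i$ on $\mathcal M$. Therefore
$$[L,\bar L]=-\tfrac i2\widehat F\,\partial_t,\qquad H_{r_0}(L)=\partial r_0([L,\bar L])=\tfrac12\widehat F. \tag{10}$$
Thus $\{r_0<0\}$ is pseudoconvex along $\mathcal M$, and strictly so exactly off the set $W\subset\mathcal M$ corresponding to $K\times\mathbb T$.

### 5.2. Closing the domain

Put $r_1=e^{\Lambda r_0}-1$ and $r_2=|z|^2+|w|^2-9$. The compact set $\Sigma=\{r_1=r_2=0\}$ lies over $\{|z|>2\}$, so it misses $W$. For large $\Lambda$, both $r_1$ and $r_2$ are strictly plurisubharmonic near $\Sigma$. Near $\Sigma$, both also have positive derivative along $w\partial_w+\bar w\partial_{\bar w}$.

Let $\tilde r$ be a regularized maximum of $r_1$ and $r_2$ with a small parameter $\epsilon$. This is a smooth convex function of $(r_1,r_2)$ whose partial derivatives are nonnegative and sum to $1$. It lies between $\max(r_1,r_2)$ and $\max(r_1,r_2)+\epsilon$, and it equals the maximum when $|r_1-r_2|\ge\epsilon$.

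For small $\epsilon$, the zeros of $\tilde r$ with $|r_1-r_2|\le\epsilon$ lie close to $\Sigma$. There $\tilde r$ is strictly plurisubharmonic and has nonzero gradient. Near every other zero, $\tilde r$ equals $r_1$ or $r_2$. On $\{|z|<2,\ |w|<3/2\}$ it equals $r_1$.

Let $\Omega$ be the component of $\{\tilde r<0\}$ containing $\{|z|<2,\ r_0<0\}$. It is a smooth bounded pseudoconvex domain. Its boundary contains
$$\mathcal M_0=\mathcal M\cap\{|z|<2\}\cong\Delta\times\mathbb T,$$
and its set of weakly pseudoconvex points is $W$.

### 5.3. The boundary estimate

Take $r_*$ from (S2) and put $r=r_*e^{-|z|^2-|w|^2}$. The function $\Phi_*=-\log(-r_*)$ satisfies $H_{\Phi_*}(\xi)\ge\alpha_*|\partial\Phi_*(\xi)|^2$. Hence $\Phi=-\log(-r)=\Phi_*+|z|^2+|w|^2$ satisfies
$$H_\Phi(\xi)\ge\alpha|\partial\Phi(\xi)|^2+\tfrac12|\xi|^2$$
for some small $\alpha\in(0,1)$. Equivalently,
$$H_r(\xi)+(1-\alpha)\frac{|\partial r(\xi)|^2}{|r|}\ge\tfrac12|r||\xi|^2\quad\text{in }\Omega. \tag{11}$$
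Set
$$\mathcal L=r_w\partial_z-r_z\partial_w,\qquad\mu=H_r(\mathcal L).$$
Then $\mathcal Lr=0$, and $\mu\ge0$ on $\overline\Omega$ by (11).

**Proposition 8.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for $f\in C^\infty(b\Omega)$,*
$$\|f\|^2\le\varepsilon\big(\|\mathcal Lf\|^2+\|\bar{\mathcal L}f\|^2\big)+C_\varepsilon\|f\|^2_{W^{-1,2}(b\Omega)}. \tag{12}$$

*Proof.* On $\mathcal M_0$, the field $\mathcal L$ is a nonvanishing multiple of $L$. Split $f$ using a cutoff supported in $\mathcal M_0$ and equal to $1$ near $W$. Apply Proposition 7 to the part near $W$, and (S1) to the other part. It follows that the set
$$\{f:\ \|f\|+\|\mathcal Lf\|+\|\bar{\mathcal L}f\|\le1\}$$
is precompact in $L^2(b\Omega)$. Ehrling's lemma gives (12). ∎

By a theorem of Matheos (see [CF, §2.1]), estimate (12) is equivalent to compactness of $N_1$ on $\Omega$. We do not rely on this, since Section 7 proves compactness directly for all $n$ and $q$.

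## 6. The domains in $\mathbb C^n$ and the failure of $(\tilde P_q)$

Write $s=(s',s'')\in\mathbb C^{q-1}\times\mathbb C^{n-q-1}$; either factor may be absent. Let $\chi(s')\ge0$ be smooth and convex, with zero set the closed unit ball $\overline{\mathbb B}$. If $q=1$, take $\chi=0$. Fix an integer $m\ge2/\alpha$ and define
$$h(s)=\chi(s')^m+|s''|^2,\qquad R=r(z,w)+h(s),$$
$$\Omega'=\{(z,w,s)\in\Omega\times\mathbb C^{n-2}:R<0\}.$$
For $n=2$ this means $h=0$ and $\Omega'=\Omega$.

The function $h$ is convex, has compact sublevel sets, and has no critical points where $h>0$. So $\Omega'$ is a smooth bounded domain. For $\tau=(\tau',\tau'')$ we have
$$H_h(\tau)\ge|\tau''|^2,\qquad\text{and}\qquad H_h(\tau)\ge\Big(1-\frac\alpha2\Big)\frac{|\partial h(\tau)|^2}{h}\quad\text{where }h>0. \tag{13}$$
The second inequality holds for each of the two summands of $h$, and it passes to their sum by Cauchy–Schwarz.

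**Lemma 9.** *There is $c>0$ such that every complex tangent vector $(\xi,\tau)\in\mathbb C^2\times\mathbb C^{n-2}$ to $b\Omega'$ satisfies*
$$H_R(\xi,\tau)\ge c\,(\mu+h)\big(|\xi|^2+|\tau''|^2\big).$$
*Consequently $\Omega'$ is pseudoconvex, and $\Lambda_q\ge c'(\mu+h)$ on $b\Omega'$ for some $c'>0$.*

*Proof.* Put $\omega=\partial r(\xi)=-\partial h(\tau)$. On $b\Omega'$ we have $h=|r|$.

If $h=0$, then $\omega=0$ and $\xi$ is a multiple of $\mathcal L$. The claim follows from $H_R\ge H_r(\xi)+|\tau''|^2$.

If $h>0$, average the inequalities in (13) with weights $\alpha/4$ and $1-\alpha/4$, and add (11). This gives
$$H_R(\xi,\tau)\ge\frac h2|\xi|^2+\frac\alpha4\Big(\frac{|\omega|^2}h+|\tau''|^2\Big). \tag{14}$$
It remains only to bound $\mu|\xi|^2$ when $h$ is small. In that case $\xi=a\mathcal L+O(|\omega|)$, with $|a|+|\omega|\le C|\xi|$. Hence
$$\mu|\xi|^2\le C\big(H_r(\xi)+C|\xi||\omega|\big).$$
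Now $H_r(\xi)\le H_R(\xi,\tau)$, and $|\xi||\omega|\le CH_R(\xi,\tau)$ by (14). This proves the inequality.

The subspace $\{\tau'=0\}$ has codimension at most $q-1$ in the complex tangent space. The bound on $\Lambda_q$ follows from the min–max principle. ∎

**Proof of Theorem 2(c).** On a $q$-dimensional complex manifold in $b\Omega'$ we would have $\Lambda_q=0$. By Lemma 9, the manifold would lie in $W\times\overline{\mathbb B}\times\{0\}$. Since $K$ has empty interior, $z$ is locally constant on it. Then $w$ takes values in a circle and is also locally constant. Only $q-1$ coordinates remain, a contradiction.

Now let $q=1$. The Levi form is positive definite where $h>0$. Where $h=0$ it equals $H_r(\xi)+|\tau''|^2$ with $\xi\in\mathbb C\mathcal L$, so it has at most one zero eigenvalue. ∎

**Proof of Theorem 2(b).** Suppose that $\lambda$ satisfies (1) and (2). On the manifold $\mathcal M_0\times\mathbb B\times\{0\}\subset b\Omega'$, consider the orthonormal tangent fields
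$$L_1=L/|L|,\qquad L_{1+i}=\partial/\partial s'_i\quad(1\le i\le q-1).$$
Since $\bar L\bar z=1$ and $L\bar w=0$, the chain rule gives
$$L\bar L\lambda=H_\lambda(L)+\lambda_{\bar w}\,[L,\bar L]\bar w .$$
By (10), the last term vanishes when $z\in K$. So, for $z\in K$,
$$H_\lambda(L_i)=L_i\bar L_i\lambda+c_i\bar L_i\lambda,$$
with smooth coefficients $c_i$ independent of $\lambda$.

Let $V=v(z)\theta(s')$, where $v$ comes from Lemma 3 and $\theta\in C_c^\infty(\mathbb B)$ is real and nonzero. If $q=1$, take $\theta=1$. The function $V$ is bounded, belongs to $W^{1,2}$, and vanishes unless $z\in K$. Integrating by parts in the coordinates $(z,t,s')$ and using (2), we get
$$\mathcal I:=\int V^2\sum_iH_\lambda(L_i)\le C\int\big(|V|+|\nabla V|\big)\,|V|\sum_i|\bar L_i\lambda|\le C\|V\|_{W^{1,2}}\,\mathcal I^{1/2}.$$
By (1), $M\|V\|^2\le\mathcal I\le C^2\|V\|^2_{W^{1,2}}$. This bounds $M$ independently of $\lambda$. So $(\tilde P_q)$ fails, and hence $(P_q)$ fails. ∎

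## 7. Compactness of $N_q$

We now prove Theorem 2(a). Norms are taken on $\Omega'$ unless otherwise indicated. Let $f$ be a coefficient of a form in the set described in (S3). By (S3) and Lemma 9,
$$\|f\|^2+\|\bar\partial f\|^2+\int_{b\Omega'}(\mu+h)|f|^2\le C. \tag{15}$$

Since $Rf$ vanishes on $b\Omega'$, we have $\|\nabla(Rf)\|\le C\|\bar\partial(Rf)\|$. Therefore
$$\|R\,\nabla f\|\le C. \tag{16}$$
By Rellich's theorem on interior subdomains, it suffices to show that
$$\int_{\{|R|<\delta\}}|f|^2\to0\quad\text{as }\delta\to0,\text{ uniformly in }f. \tag{17}$$

**Step 1: a maximal estimate.** This is the integration by parts underlying Derridj's estimates [De]. The field $\mathcal L$ is divergence free and tangent to $b\Omega'$, so
$$\|\mathcal Lf\|^2=\|\bar{\mathcal L}f\|^2+([\mathcal L,\bar{\mathcal L}]f,f).$$
Write $[\mathcal L,\bar{\mathcal L}]=Z-\bar Z$ with $Z$ of type $(1,0)$. Then $ZR=\mu$, and
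$$(Zf,f)=\int_{b\Omega'}\frac{\mu}{|\nabla R|}|f|^2-(f,\bar Zf)+O(\|f\|^2).$$
All the resulting terms are controlled by (15). Thus
$$\|\mathcal Lf\|+\|\bar{\mathcal L}f\|\le C. \tag{18}$$

Now fix $0<\kappa<1$.

**Step 2: the region $|R|\le\kappa h$.** This region is empty if $n=2$. For $\varphi\in C^\infty(\overline{\Omega'})$ and $\delta>0$ we have
$$\int_{\{|R|<\delta\}}|\varphi|^2\le C\delta\Big(\|\bar\partial\varphi\|^2+\int_{b\Omega'}|\varphi|^2\Big). \tag{19}$$
To see this, write $\varphi=\varphi_0+\varphi_1$, where $\varphi_1$ is the harmonic extension of the boundary values. The $L^2$ norms of $\varphi_1$ on $\Omega'$, and on the level sets of $R$ near the boundary, are at most $C\|\varphi\|_{L^2(b\Omega')}$. The function $\varphi_0$ vanishes on the boundary and has Laplacian $4\sum\partial_j\bar\partial_j\varphi$, so $\|\varphi_0\|_{W^{1,2}}\le C\|\bar\partial\varphi\|$. The trace theorem now gives (19).

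With $\phi$ as in (8), apply (19) to
$$\varphi=2^{-j/2}\phi(2^jh)f,\qquad\delta=2^{1-j}\kappa .$$
Let $O_j=\{2^{-j-1}<h<2^{1-j}\}$. On $\Omega'$, the function $h$ is bounded and $|\nabla h|\le C\sqrt h$. Hence $|\bar\partial\varphi|\le C(|f|+|\bar\partial f|)\mathbf 1_{O_j}$. After division by $2^{-j}$ we obtain
$$\int_{\{|R|\le\kappa h\}}\phi(2^jh)^2|f|^2\le C\kappa\Big(\int_{\Omega'\cap O_j}\big(|f|^2+|\bar\partial f|^2\big)+\int_{b\Omega'\cap O_j}h|f|^2\Big).$$
The sets $O_j$ have bounded overlap. Summing over $j$ and using (15) gives
$$\int_{\{|R|\le\kappa h\}}|f|^2\le C\kappa. \tag{20}$$

**Step 3: the region $\kappa h<|R|<\delta$.** Identify a collar of $b\Omega$ in $\overline\Omega$ with $b\Omega\times[0,d_0]$, the second coordinate being $d=-r$. Fix $s$ such that $d_1:=(1+\kappa)h(s)\le d_0/2$. For $d\in[d_1,d_0]$, let $f_d=f(\cdot,d,s)\in C^\infty(b\Omega)$.

In these coordinates, the field $\mathcal L$ at level $d$ differs from $\mathcal L|_{b\Omega}$ by a field with coefficients $O(d)$. Also $d\le(1+\kappa^{-1})|R|$ when $d\ge d_1$. So the boundary fields applied to $f_d$ satisfy, pointwise,
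$$|\mathcal Lf_d|+|\bar{\mathcal L}f_d|\le|\mathcal Lf|+|\bar{\mathcal L}f|+C_\kappa|R\,\nabla f|. \tag{21}$$

Next, $\partial_d$ is the sum of a $(0,1)$ field and a complex vector field tangent to the level sets of $d$. Therefore
$$\|\partial_df_d\|_{W^{-1,2}(b\Omega)}\le C\big(\|f_d\|_{L^2(b\Omega)}+\|(\bar\partial f)_d\|_{L^2(b\Omega)}\big).$$
The one-dimensional Sobolev inequality gives
$$\sup_{d_1\le d\le d_0}\|f_d\|^2_{W^{-1,2}(b\Omega)}\le C\int_{d_1}^{d_0}\big(\|f_d\|^2_{L^2(b\Omega)}+\|(\bar\partial f)_d\|^2_{L^2(b\Omega)}\big)\,\mathrm dd. \tag{22}$$

In the region $\kappa h<|R|<\delta$ we have $h<\delta/\kappa$ and $d_1<d<d_1+\delta$. For $\delta$ small in terms of $\kappa$, the preceding estimates therefore apply. Apply (12) to $f_d$, and integrate over $d\in(d_1,d_1+\delta)$ and over $\{s:h(s)<\delta/\kappa\}$. By (15), (16), (18), (21) and (22),
$$\int_{\{\kappa h<|R|<\delta\}}|f|^2\le C_\kappa\varepsilon+C'_\varepsilon\delta .$$

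Together with (20), this gives
$$\int_{\{|R|<\delta\}}|f|^2\le C\kappa+C_\kappa\varepsilon+C'_\varepsilon\delta .$$
Choose $\kappa$, then $\varepsilon$, then $\delta$ small. This proves (17), so $N_q$ is compact on $\Omega'$. Theorems 1 and 2 are proved. ∎
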